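\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diag}{Diag}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Solving noncritical semidefinite programs]{Solving noncritical real and nonarchimedean\\ semidefinite programs using Shapley operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allamigeon, Gaubert, and Skomra reduced semidefinite feasibility over Puiseux series to stochastic games, assuming that the valuations of the input are generic. We remove the assumption on the valuations. We attach to any linear matrix inequality a Shapley operator that can be evaluated efficiently at all scales. With the recent algorithm for sup-norm contractions, this gives a procedure which, in time polynomial in the input size and in $\log(1/\eps)$, finds either that the inequality is infeasible, or that it becomes feasible after a relative perturbation of size $\eps$. The result also holds over the reals, with no bound on the solutions and no strict feasibility assumption. For every choice of valuations, we decide feasibility exactly in polynomial time for all but an exponentially small fraction of the leading coefficients.
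\end{abstract}

\maketitle

\section{Introduction}

The semidefinite feasibility problem asks whether an affine space of symmetric matrices contains a positive semidefinite one. The ellipsoid method and interior point methods solve it approximately in polynomial time, once the solutions are confined to a ball whose radius is part of the input~\cite{GLS88,dKV16}. This is a serious restriction. All the solutions may be doubly exponentially large~\cite{PK97,PT24}, and this happens even for sums-of-squares relaxations~\cite{OD17}.

Programs whose variables have very different orders of magnitude are naturally modelled over the field of Puiseux series, where the order of magnitude of a series is its valuation. Allamigeon, Gaubert, and Skomra~\cite{AGS18} proved that, when the valuations of the input avoid a certain union of hyperplanes, feasibility over this field is polynomial-time equivalent to solving a stochastic mean payoff game. Their hypothesis excludes the instances in which terms of equal magnitude compete, and real instances are the extreme case of this. They ended with two questions. Can the genericity condition be weakened by taking leading coefficients into account? Can the approach handle real instances, without making the parameter of the series huge?

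\subsection*{Description of main results}

We answer both questions positively. Multiply the diagonal of a linear matrix inequality by a real number $\lambda>0$. There is a threshold $\lambda^*\in[0,+\infty]$ above which the inequality is feasible, and below which it is not. We call the instance \emph{critical} if $\lambda^*=1$. The generic instances of~\cite{AGS18} all satisfy $\lambda^*\in\{0,+\infty\}$.

Our first result (Theorem~\ref{th:real}) concerns arbitrary real instances with rational entries. In time polynomial in the input size and in $\log(1/\eps)$, we either find that the instance is infeasible, or compute a point that is feasible for $\lambda=1+\eps$. No bounding ball and no interior point are needed, and linear constraints are satisfied exactly. Every noncritical instance is thus decided exactly, in time polynomial in its size and in the number of bits needed to tell $\lambda^*$ from $1$. The same decision procedure works over Puiseux series when the entries are arbitrary polynomials in dense encoding (Theorem~\ref{th:dense}).

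We then consider the input model of~\cite{AGS18}, in which valuations are written in binary. With no genericity assumption, we compute in polynomial time an answer that is correct for an entrywise relative $\eps$-perturbation of the input (Theorem~\ref{th:backward}). This also holds when the parameter is replaced by any positive rational number. Finally, we give an explicit condition on the leading terms under which feasibility is decided exactly (Theorem~\ref{th:leading}). For \emph{every} choice of signs and valuations, this takes polynomial time for all but an exponentially small fraction of the leading coefficients (Corollary~\ref{cor:generic}).

We do not settle the critical case. A polynomial-time algorithm for all instances would solve exact real semidefinite feasibility, which remains open; see Section~\ref{sec:conclusion}.

\subsection*{Related work}

The closest work is~\cite{AGS18}, together with the description of generic tropical spectrahedra in~\cite{AGS20}. For Metzler matrices, genericity can be replaced by the assumption that the largest value of the game is nonzero~\cite{AGS18}; see also~\cite{AGKS18}. This again forces $\lambda^*\in\{0,+\infty\}$. Bodirsky, Loho, and Skomra~\cite{BLS24} reduced stochastic games to real semidefinite feasibility. Our reduction goes the other way, from real programs to fixed points of Shapley operators.

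The complexity of such fixed points changed in 2026. Quasipolynomial algorithms were given by OpenAI for stochastic mean payoff games~\cite{OAI26a}, and by Soleymani and Farina for sup-norm contractions~\cite{SF26}. OpenAI then announced a strongly polynomial algorithm for linear programming~\cite{OAI26b}, and Fearnley~\cite{Fea26} presented a polynomial-time solution of the contraction problem, which he credits to OpenAI. Together with~\cite{AGS18}, this solves the instances with generic valuations in polynomial time. We know of no comparable result for semidefinite programs with arbitrary valuations, or for real ones without a bounding ball.

We use the contraction algorithm as a black box (Theorem~\ref{th:contraction}). It comes from recent unrefereed preprints, and our polynomial bounds depend on it. Our contribution is the polynomial-time reduction to the contraction problem, which does not.

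Several ingredients have classical origins. Solving a bounded problem in order to detect a coordinate that should be rescaled is the principle of Chubanov's algorithm~\cite{Chu15}. Perturbations of a positive definite matrix relative to its diagonal are used by Demmel and Veseli\'c~\cite{DV92}, and entrywise backward errors go back to Oettli and Prager~\cite{OP64}.

\section{Statement of the problem and illustration of our approach}\label{sec:statement}

Let $\K$ be the real closed field of absolutely convergent generalized Puiseux series in a parameter $t$, as in~\cite{AGS18}. The parameter is larger than every real number. A nonzero series has a \emph{leading term} $ct^a$, whose exponent $a$ is its \emph{valuation}. The valuation of $0$ is $-\infty$. A series of negative valuation is \emph{infinitesimal}. The letter $\F$ stands for $\R$ or $\K$, and $[n]=\{1,\dots,n\}$.

An \emph{instance} consists of a pencil $Q(x)=x_1Q^{(1)}+\dots+x_nQ^{(n)}$ of symmetric $m\times m$ matrices over $\F$, and an integer $p\in[n]$. It is \emph{feasible} if some $x\in\F^n$ satisfies
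\begin{equation}\label{eq:feasible}
x_1,\dots,x_p\geq 0,\qquad x_1+\dots+x_p>0,\qquad Q(x)\succeq 0 .
\end{equation}
For $p=n$, this is the nontriviality problem of~\cite{AGS18}. For $p=1$, it is the usual affine feasibility problem with free variables.

For a symmetric matrix $X$ and a real $\lambda>0$, let $X_\lambda$ be obtained from $X$ by multiplying its diagonal by $\lambda$. We put $Q_\lambda(x)=Q(x)_\lambda$. If $X_\lambda\succeq0$, then $X_\mu\succeq0$ for all $\mu\geq\lambda$.

\begin{definition}
The \emph{threshold} and the \emph{margin} of an instance are
\[
\lambda^*(Q)=\inf\{\lambda\in\R_{>0}\colon Q_\lambda\text{ is feasible}\},\qquad
\rho(Q)=\min\{1,|\lambda^*(Q)-1|\},
\]
where $\inf\emptyset=+\infty$. An \emph{$\eps$-test} for $Q$ outputs a true statement among the following two: ``$Q$ is infeasible'' and ``$Q_{1+\eps}$ is feasible''.
\end{definition}

At least one of these statements is true. Throughout the paper, $\eps\leq1$ is a power of $1/2$.

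\begin{lemma}\label{lem:decision}
If $\rho(Q)>0$, then the feasibility of $Q$ can be decided, without knowing $\rho(Q)$, by $O(1+\log(1/\rho(Q)))$ $\eps$-tests for $Q$ or $Q_{1/(1+\eps)}$, all with $\eps\geq\rho(Q)/2$.
\end{lemma}

\begin{proof}
Test both instances for $\eps=1/2,1/4,\dots$. Stop when the first test says that $Q$ is infeasible, or when the second says that $(Q_{1/(1+\eps)})_{1+\eps}=Q$ is feasible. Suppose that $\eps<\rho(Q)$. If $\lambda^*>1$, then $Q_{1+\eps}$ is infeasible, so the first test stops the process. If $\lambda^*<1$, then $1/(1+\eps)>1-\eps>\lambda^*$, so $Q_{1/(1+\eps)}$ is feasible and the second test stops it.
\end{proof}

Two examples show the difficulties that we have to handle together.

\begin{example}
Let $p=n=2$, let $c>0$ be real, and consider
\[
Q(x)=\begin{bmatrix} c\,t\,x_1&-x_2&0\\ -x_2&t^{-1}x_1&0\\ 0&0&x_2-x_1\end{bmatrix}.
\]
The game of~\cite{AGS18} has value zero and does not depend on $c$. For $x\geq0$, the inequality $Q_\lambda(x)\succeq0$ reads $x_1\leq x_2\leq\lambda\sqrt c\,x_1$. Hence $\lambda^*=1/\sqrt c$, and feasibility depends on a leading coefficient.
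\end{example}

\begin{example}
Let $p=n$, and consider Khachiyan's real system $x_2\geq2x_1$ and $x_1x_{k+1}\geq x_k^2$ for $2\leq k<n$, written with blocks of order $1$ and $2$. Here $\lambda^*=0$. Yet every solution satisfies $x_n\geq2^{2^{n-2}}x_1$. So no polynomial number of bits of absolute precision separates $x_1$ from zero after normalization.
\end{example}

Our approach treats magnitudes and coefficients separately. We guess the magnitudes $4^{z_i}$ of the diagonal entries of a solution. Given $z$, a bounded and strictly feasible semidefinite program finds the largest value $4^{F_i(z)}$ that the $i$-th of these entries can take, up to a small relative error in the constraints. This program accounts for the coefficients and their cancellations. The map $F$ is a Shapley operator, so that finding a consistent guess is a nonexpansive fixed point problem. Its variables are exponents, and they have polynomially many bits.

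\section{Preliminary results}

\subsection{Three known theorems}

We write $\|\cdot\|$ for the sup-norm.

\begin{theorem}[OpenAI; see Fearnley~\cite{Fea26}]\label{th:contraction}
Let $f\colon[0,1]^d\to[0,1]^d$ satisfy $\|f(x)-f(y)\|\leq(1-\gamma)\|x-y\|$, where $0<\gamma<1$. Suppose that $f$ can be evaluated exactly at a rational point in time polynomial in a parameter $\ell$ and in the size of the point. Then a rational $x$ with $\|f(x)-x\|\leq\delta$ can be found in time polynomial in $\ell$, $d$, $\log(1/\gamma)$, and $\log(1/\delta)$.
\end{theorem}

The conclusion extends to a nonexpansive map $f$: apply the theorem to $(1-\delta/2)f$ with tolerance $\delta/2$.

\begin{theorem}[\cite{GLS88}; see also~\cite{dKV16}]\label{th:ellipsoid}
Consider a rational spectrahedron that contains the ball of radius $r$ about the origin and is contained in the ball of radius $R$, and a rational linear objective. Given $r$, $R$, and $\sigma>0$, a rational point of the spectrahedron whose value is within $\sigma$ of the maximum can be found in time polynomial in the bit size of all these data.
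\end{theorem}

\begin{theorem}[{\cite[Section~5]{BLS24}, from quantifier elimination~\cite{BPR06}}]\label{th:qe}
There is an absolute constant $C$ with the following property. Consider a finite system of weak or strict polynomial inequalities in $T,x_1,\dots,x_n$, of degree at most $D$, where $D\geq2$, with integer coefficients of bit length at most $\tau$. For every real $T>2^{\tau D^{Cn}}$, the system has a solution in $\R^n$ if and only if the system obtained by putting $T=t$ has a solution in $\K^n$.
\end{theorem}

The statement in~\cite{BLS24} uses formal Puiseux series. This makes no difference, since both fields are real closed extensions of the ordered field $\R(t)$.

\subsection{Bases adapted to a scaling}\label{sec:bases}

Put $d=p+m$, and associate with an instance the space of block diagonal matrices
\[
W=\{\Diag(x_1,\dots,x_p,Q(x))\colon x\in\F^n\}.
\]
We identify a symmetric $d\times d$ matrix with a vector indexed by $E=\{(i,j)\colon 1\leq i\leq j\leq d\}$. The parametrization above is then $x\mapsto Ax$, and we call $A\in\F^{E\times n}$ the \emph{coefficient matrix} of the instance. The \emph{support} of a symmetric matrix is the set of indices of its nonzero rows. If $X_\lambda\succeq0$, this is the set of $i$ with $X_{ii}>0$. So $Q_\lambda$ is feasible if and only if some $X\in W$ with $X_\lambda\succeq0$ has a support that meets $[p]$.

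For $S\subset[d]$, let $W_S$ consist of the matrices of $W$ whose support lies in $S$. We regard them as $S\times S$ matrices. Given a \emph{scaling} $\nu\in\F_{>0}^S$, we write $\hat X_{ij}=X_{ij}/(\nu_i\nu_j)$. We build a basis of $W_S$ by Gaussian elimination with partial pivoting, arranged so that only minors of $A$ appear.

We maintain a list $I$ of rows and a list $J$ of columns with $\det A_{I,J}\neq0$, both initially empty. For $k\notin J$, define $U^k\in\F^E$ by
\[
U^k_e=\det A_{(I,e),(J,k)} .
\]
Expansion along the last row shows that $U^k$ is a combination of the columns in $J$ and of column $k$, the latter with a nonzero coefficient. Moreover, $U^k$ vanishes on $I$. As $A_{I,J}$ is invertible, the vectors $U^k$ span $W^I=\{X\in W\colon X_e=0\text{ for all }e\in I\}$. To \emph{pivot} on $(e,k)$, where $U^k_e\neq0$, is to append $e$ to $I$ and $k$ to $J$. Note that $W^I=\F U^k\oplus W^{(I,e)}$.

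First, pivot on pairs with $e\notin S\times S$ for as long as possible. At the end, all the $U^k$ vanish outside $S\times S$, so that $W^I=W_S$. Then repeat the following while some $U^k$ is nonzero: choose such a $k$, choose $e$ with $|\hat U^k_e|\geq\frac12\|\hat U^k\|$, record the matrix $U^k/\hat U^k_e$, and pivot on $(e,k)$. Call the recorded matrices $V_1,\dots,V_r$, so that $r\leq n$.

\begin{lemma}\label{lem:basis}
The matrices $V_1,\dots,V_r$ form a basis of $W_S$, and $\|\hat V_l\|\leq2$ for all $l$. If $X=\sum_l y_lV_l$, then $|y_l|\leq3^{l-1}\|\hat X\|$.
\end{lemma}

\begin{proof}
The first two claims follow from the construction. Let $e_l$ be the row chosen when $V_l$ was recorded. The entry of $\hat V_j$ at $e_l$ is $1$ if $j=l$, and $0$ if $j>l$. Hence $|y_l|\leq\|\hat X\|+2\sum_{j<l}|y_j|$, and we conclude by induction.
\end{proof}

\section{Spectrahedral cones and Shapley operators}\label{sec:shapley}

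In this section and the next, $\F=\R$. Fix a nonempty set $S\subset[d]$, and put $\eta=\eps/(256d)$. With a vector $z\in\R^S$ we associate the scaling $\nu_i=2^{z_i}$. If $c$ is a real number, $z+c$ denotes the vector with entries $z_i+c$.

\begin{definition}
For $z\in\R^S$ and $i\in S$, let
\begin{gather*}
P(z)=\bigl\{X\in W_S\colon X+\eta\Diag(4^{z_j})_{j\in S}\succeq0,\ \ X_{jj}\leq4^{z_j}\text{ for all }j\in S\bigr\},\\
F_i(z)=\log_4\max_{X\in P(z)}X_{ii},\qquad \omega_i(z)=4^{F_i(z)-z_i}.
\end{gather*}
\end{definition}

After scaling, the constraints read
\begin{equation}\label{eq:scaled}
\hat X\succeq-\eta\,\mathrm{Id},\qquad \hat X_{jj}\leq1\quad(j\in S).
\end{equation}
They imply $\|\hat X\|\leq1+\eta\leq2$. So $P(z)$ is compact and contains $0$, and $\omega_i(z)\in[0,1]$ is the maximum of $\hat X_{ii}$ under~\eqref{eq:scaled}. We allow $F_i(z)=-\infty$.

\begin{lemma}\label{lem:monotone}
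The map $F$ is order preserving, and $F(z+c)=F(z)+c$ for all $c\in\R$. In particular, $\omega_i(z)$ depends only on the differences $z_j-z_i$, and is nondecreasing in each of them.
\end{lemma}

\begin{proof}
If $z\leq z'$, then $P(z)\subset P(z')$. Moreover, $P(z+c)=4^cP(z)$.
\end{proof}

The next result replaces the description of generic tropical spectrahedra used in~\cite{AGS18}. It says, roughly, that exact solutions give points with $F(z)\geq z-O(1)$, and that such points give solutions of the perturbed problem. It holds for every space $W$.

\begin{theorem}\label{th:sandwich}
Let $z\in\R^S$.
\begin{enumerate}
\item[(i)] Let $X\in W_S$ be positive semidefinite with support $S'\neq\emptyset$, and put $v_j=\lceil\log_4X_{jj}\rceil$ for $j\in S'$. If $i$ minimizes $z_j-v_j$ over $j\in S'$, then $\omega_i(z)\geq1/4$.
\item[(ii)] For each $i\in S$, let $X^{(i)}\in P(z)$ satisfy $\hat X^{(i)}_{ii}\geq1/128$. Then $X=\sum_{i\in S}X^{(i)}$ has support $S$, and $X_{1+\eps}\succeq0$.
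\end{enumerate}
\end{theorem}

\begin{proof}
(i) The matrix $X'=4^{z_i-v_i}X$ is positive semidefinite. We have $X'_{jj}\leq4^{z_i-v_i+v_j}\leq4^{z_j}$ for $j\in S'$, and $X'_{jj}=0$ otherwise. So $X'\in P(z)$, and $X'_{ii}\geq4^{z_i-1}$.

(ii) Summing~\eqref{eq:scaled} gives $\hat X\succeq-(\eps/256)\,\mathrm{Id}$. Since $\hat X^{(j)}_{ii}\geq-\eta$ for all $j$, we also have $\hat X_{ii}\geq1/128-d\eta\geq1/256$. Multiplying the diagonal of $\hat X$ by $1+\eps$ therefore adds at least $\eps/256$ to each diagonal entry, so that $\hat X_{1+\eps}\succeq0$. This matrix is congruent to $X_{1+\eps}$.
\end{proof}

\begin{remark}
The map $F$ is the Shapley operator of a stochastic game with perfect information and infinite action sets. As $X=0$ is strictly feasible, semidefinite duality gives $4^{F_i(z)}=\min_a\sum_ja_j4^{z_j}$. Here $a_j=u_j+\eta Y_{jj}$, where $u\geq0$ and $Y\succeq0$ satisfy $X_{ii}+\langle Y,X\rangle=\sum_ju_jX_{jj}$ for all $X\in W_S$. Hence
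\[
F_i(z)=\min_a\max_\pi\sum_j\pi_j\bigl(\log_4(a_j/\pi_j)+z_j\bigr),
\]
where $\pi$ ranges over probability vectors. Player Min picks a dual certificate, Player Max picks $\pi$, and the next state is drawn according to $\pi$. The proofs below do not use this interpretation.
\end{remark}

\section{Algorithms}\label{sec:algo}

To cover Puiseux series later, we must allow coefficient matrices that are too large to be written down. Let $A\in\Z^{E\times n}$ have entries of bit length at most a known integer $H$, let $W$ be its column space, and put
\[
\ell=d+n+\lceil\log_2H\rceil+\log_2(1/\eps).
\]
We access $A$ through a \emph{minor oracle}. Given a square submatrix with determinant $\Delta$ and a precision $s\geq2$, this deterministic subroutine returns integers $\mu,w$ such that $|\mu2^w-\Delta|\leq2^{-s}|\Delta|$, where $\mu$ has $O(s)$ bits. In particular, it detects whether $\Delta=0$. In Sections~\ref{sec:evaluation} and~\ref{sec:fixed}, \emph{polynomial time} means that the number of bit operations, the number of oracle calls, and the precision of each call are polynomial in $\ell$.

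\subsection{Evaluating the operator}\label{sec:evaluation}

\begin{lemma}\label{lem:evaluation}
Let $z\in\Z^S$ and the rational $\sigma\in(0,1)$ have size polynomial in $\ell$, and let $i\in S$. In polynomial time, we can compute a rational $\tilde\omega$ with $|\tilde\omega-\omega_i(z)|\leq5\sigma$, and a rational vector $y$ such that $X=\sum_ly_lV_l$ belongs to $P(z)$ and satisfies $\hat X_{ii}\geq\omega_i(z)-5\sigma$.
\end{lemma}

\begin{proof}
Each entry of $\hat U^k$ is a minor times a power of two whose exponent is known in binary. So the pivots of Section~\ref{sec:bases} can be chosen in polynomial time, using precision $s=2$. If $r=0$, then $\omega_i(z)=0$ and we are done.

Each entry of $\hat V_l$ is a ratio of two minors times a power of two, and has modulus at most $2$. We can therefore compute rational symmetric matrices $\tilde V_l$ of polynomial size with $\|\tilde V_l-\hat V_l\|\leq\sigma\eta/(dn3^n)$. Entries whose exponent is very negative are replaced by $0$ without being expanded. On the cube $\|y\|\leq3^n$, the matrices $\hat X(y)=\sum_ly_l\hat V_l$ and $\tilde X(y)=\sum_ly_l\tilde V_l$ differ by at most $\sigma\eta$ in spectral norm.

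Let $\mathcal C$ be the set of points of this cube for which $\hat X(y)$ satisfies~\eqref{eq:scaled}, with objective $\hat X(y)_{ii}$. By Lemma~\ref{lem:basis}, the set $\mathcal C$ parametrizes all of $P(z)$, so the maximum is $\omega_i(z)$. Define $\tilde{\mathcal C}$ and its objective in the same way from $\tilde X$. If $y$ belongs to one of these two sets and has value $\alpha\leq1$ there, then $y/(1+\sigma)$ belongs to the other, where its value is at least $(\alpha-\sigma)/(1+\sigma)\geq\alpha-2\sigma$. Hence the two maxima differ by at most $2\sigma$.

The rational spectrahedron $\tilde{\mathcal C}$ contains the cube $\|y\|\leq\eta/(3dn)$. Theorem~\ref{th:ellipsoid} gives a point $\tilde y\in\tilde{\mathcal C}$ that is optimal up to $\sigma$. We return its value as $\tilde\omega$, and $y=\tilde y/(1+\sigma)$.
\end{proof}

The support of a sum of positive semidefinite matrices is the union of their supports. So the positive semidefinite matrices of $W$ have a largest support, which we denote by $S^*$.

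\begin{lemma}\label{lem:range}
We can compute an integer $B\geq2$, of size polynomial in $\ell$, such that $W$ contains a matrix $X^*\succeq0$ with support $S^*$ and $4\leq X^*_{ii}\leq4^{B-1}$ for all $i\in S^*$.
\end{lemma}

\begin{proof}
Consider the system in $(T,x)$ stating that the principal minors of the symmetric matrix $X=Ax$ are nonnegative, and that $4\leq X_{ii}\leq T$ for $i\in S^*$. It is solvable for all large $T$. Its degree is at most $d$, and its coefficients have bit length $O(d(H+\log(nd)))$. By Theorem~\ref{th:qe}, it is solvable for $T=4^{B-1}$, where $B$ depends only on $d,n,H$ and $\log B=O(\log H+n\log d)$.
\end{proof}

Rounding errors may destroy the monotonicity of $F$, which we need in order to apply Theorem~\ref{th:contraction}. We restore it with a small linear term. Let
\[
\Omega=\{x\in\R^S\colon x_j-x_k\leq B\text{ for all }j,k\in S\}.
\]

\begin{lemma}\label{lem:signs}
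There is a map $b\colon\Omega\cap\Z^S\to\{-1,1\}^S$, computable in polynomial time, such that:
\begin{enumerate}
\item[(i)] if $z_j-z_i\leq z'_j-z'_i$ for all $j$, then $b_i(z)\leq b_i(z')$;
\item[(ii)] if $\omega_i(z)\geq1/4$, then $b_i(z)=1$, and if $b_i(z)=1$, then $\omega_i(z)\geq1/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=1/(16dB)$. Apply Lemma~\ref{lem:evaluation} to the vector $z-z_i$ with $\sigma=\kappa/10$. We get a number $\tilde\omega_i(z)$ within $\kappa/2$ of $\omega_i(z)$, which depends only on $i$ and $z-z_i$. Let
\[
\phi_i(z)=\tilde\omega_i(z)+\kappa\sum_{j\in S}(z_j-z_i),
\]
and put $b_i(z)=1$ if and only if $\phi_i(z)\geq1/8$. Since $|\phi_i(z)-\omega_i(z)|\leq\kappa/2+(d-1)B\kappa\leq1/16$, we obtain~(ii).

In~(i), there is nothing to prove if $z-z_i=z'-z'_i$. Otherwise, on passing from $z$ to $z'$, the linear term increases by at least $\kappa$. By Lemma~\ref{lem:monotone}, the term $\tilde\omega_i$ decreases by at most $\kappa$. So $\phi_i(z)\leq\phi_i(z')$.
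\end{proof}

\subsection{Reduction to a fixed point problem}\label{sec:fixed}

\begin{proposition}\label{prop:step}
Given a nonempty set $S\supset S^*$, we can find in polynomial time either an index $i\in S\setminus S^*$, or a vector $z\in\Z^S$ such that $\omega_i(z)\geq1/64$ for all $i\in S$.
\end{proposition}

\begin{proof}
For $z\in\Omega\cap\Z^S$, let $h(z)=z+b(z)/2$. This map is order preserving. Indeed, let $z\leq z'$. If $z_i<z'_i$, then $h_i(z)\leq z_i+1/2\leq z'_i-1/2\leq h_i(z')$. If $z_i=z'_i$, we use Lemma~\ref{lem:signs}(i).

We extend $h$ to $\Omega$ by the usual simplicial (Lov\'asz) interpolation:
\[
\bar h(x)=\int_0^1h(\lfloor x+u\rfloor)\,du=x+\frac12\int_0^1b(\lfloor x+u\rfloor)\,du .
\]
The floor is taken entrywise, and it preserves $\Omega$ because $B$ is an integer. The first formula shows that $\bar h$ is order preserving. By Lemma~\ref{lem:signs}(i), the second integrand has period $1$ in $u$, so $\bar h(x+c)=\bar h(x)+c$ for all real $c$. These two properties imply that $\bar h$ is nonexpansive. The integrand is a step function with at most $d+1$ steps, so $\bar h$ can be evaluated exactly at rational points in polynomial time.

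Let $g(x)$ be the entrywise projection of $\bar h(x)$ on $[0,B]^S$. This is a nonexpansive self-map of $[0,B]^S$. After rescaling the cube, Theorem~\ref{th:contraction} with $\delta=1/(4B)$ gives a point $x\in[0,B]^S$ such that
\begin{equation}\label{eq:fixed}
\|g(x)-x\|\leq1/4 .
\end{equation}

Take $X^*$ from Lemma~\ref{lem:range}, and put $v_j=\lceil\log_4X^*_{jj}\rceil\in[1,B-1]$ for $j\in S^*$. We claim that $x_j\geq v_j$ on $S^*$. If not, let $i\in S^*$ minimize $x_j-v_j$, so that $x_i<v_i\leq B-1$. As $v$ is integral, $i$ also minimizes $\lfloor x_j+u\rfloor-v_j$ over $S^*$, for every $u$. By Theorem~\ref{th:sandwich}(i) and Lemma~\ref{lem:signs}(ii), we have $b_i(\lfloor x+u\rfloor)=1$ for every $u$. So $g_i(x)=x_i+1/2$, contrary to~\eqref{eq:fixed}. This proves the claim.

Consequently, if $x_i<1$ for some $i$, then $i\notin S^*$, and we return $i$. Otherwise, we return $z=\lceil x\rceil$. To check this output, fix $i\in S$. There is $u\in[0,1)$ such that $z'=\lfloor x+u\rfloor$ satisfies $b_i(z')=1$, since otherwise $g_i(x)=x_i-1/2$. We have $z-1\leq z'\leq z$. By Lemmas~\ref{lem:monotone} and~\ref{lem:signs}(ii),
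\[
F_i(z)\geq F_i(z')\geq z'_i-2\geq z_i-3 .\qedhere
\]
\end{proof}

\begin{theorem}\label{th:core}
Given a minor oracle, we can compute in polynomial time a set $S\subset[d]$ such that:
\begin{enumerate}
\item[(i)] the support of every positive semidefinite matrix of $W$ is contained in $S$;
\item[(ii)] some $X\in W$ with support $S$ satisfies $X_{1+\eps}\succeq0$.
\end{enumerate}
We also obtain the coordinates of $X$ in a basis $V_1,\dots,V_r$ as in Section~\ref{sec:bases}.
\end{theorem}

\begin{proof}
Start with $S=[d]$, and apply Proposition~\ref{prop:step} repeatedly, removing from $S$ each index that it returns. The inclusion $S\supset S^*$ is preserved. If $S$ becomes empty, take $X=0$. Otherwise, we reach a vector $z$ with $\omega_i(z)\geq1/64$ for all $i\in S$. Lemma~\ref{lem:evaluation} with $\sigma=1/640$ then provides the matrices required by Theorem~\ref{th:sandwich}(ii).
\end{proof}

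If $A$ is the coefficient matrix of an instance $Q$, Theorem~\ref{th:core} performs an $\eps$-test. Indeed, $Q$ is infeasible if $S\cap[p]=\emptyset$, and $Q_{1+\eps}$ is feasible otherwise.

\subsection{The archimedean feasibility problem}

From now on, running times are in the ordinary bit model.

\begin{theorem}\label{th:real}
Let $Q$ be a real instance with rational entries, of bit size $L$. In time polynomial in $L$ and $\log(1/\eps)$, we can either find that $Q$ is infeasible, or compute a solution of $Q_{1+\eps}$. The solution is returned in the form $x=\sum_{l=1}^r2^{w_l}\xi_l$, where $r\leq n$, the $\xi_l$ are rational vectors, and the integers $w_l$ are written in binary.

If $\rho(Q)>0$, we can decide whether $Q$ is feasible, and compute an exact solution in this form if it is, in time polynomial in $L$ and $\log(1/\rho(Q))$.
\end{theorem}

\begin{proof}
Multiply $Q$ by a common denominator. The minors of $A$ can be computed exactly in polynomial time, so Theorem~\ref{th:core} applies. Each $V_l$ is a power of two times a matrix $U^k/U^k_e$, and $U^k$ is the image under $A$ of a vector of cofactors. This gives the stated form of $x$. The last statement follows from Lemma~\ref{lem:decision} and its proof.
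\end{proof}

In particular, suppose that some solution makes $Q(x)$ positive definite, with least eigenvalue at least $2^{-s}$ after scaling to unit diagonal. Then $\rho(Q)\geq2^{-s}$, and we find an exact solution in time polynomial in $L$ and $s$, however large the solutions are.

\section{The nonarchimedean feasibility problem}

For a positive integer $q$, the substitution $t\mapsto t^q$ is an automorphism of the ordered field $\K$. So rational exponents written in binary can be made integral in polynomial time, and we assume that the exponents in the input are integers.

\subsection{Polynomial entries}

\begin{proposition}\label{prop:transfer}
Let $Q$ be an instance over $\K$ with entries in $\Q[t,t^{-1}]$, given by their nonzero terms with exponents in binary, of total size $L$. Suppose that the leading term of any minor of its coefficient matrix can be computed in time polynomial in $L$. Then an $\eps$-test for $Q$ can be performed in time polynomial in $L$ and $\log(1/\eps)$.
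\end{proposition}

\begin{proof}
After multiplying $Q$ by a positive monomial, its entries lie in $\Z[t]$. Put $L'=L+\log_2(1/\eps)$. Write~\eqref{eq:feasible} for $Q$ and for $Q_{1+\eps}$ using principal minors. The degrees are at most exponential in a polynomial of $L'$, and the coefficients have polynomial bit length. By Theorem~\ref{th:qe}, there is a polynomial $q$ such that, for $\theta=2^{q(L')}$, each of the two instances is feasible over $\K$ if and only if its specialization at $t=2^\theta$ is feasible over $\R$. This remains true if $q$ is increased.

We apply Theorem~\ref{th:core} to the specialization of $Q$. The corresponding parameter $\ell$ is polynomial in $L'+\log\theta$, and so is the precision required from the oracle. Each minor of the coefficient matrix is an integer polynomial in $t$ whose coefficients have absolute sum at most $2^{q'(L)}$, for a fixed polynomial $q'$. At $t=2^\theta$, its leading term approximates it with relative error $O(2^{q'(L)-\theta})$. For a large enough polynomial $q$, the leading terms therefore answer all the oracle calls.
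\end{proof}

\begin{theorem}\label{th:dense}
Let $Q$ be any instance over $\K$ with entries in $\Q[t]$, in dense encoding of size $L$. An $\eps$-test for $Q$ can be performed in time polynomial in $L$ and $\log(1/\eps)$. If $\rho(Q)>0$, then feasibility can be decided in time polynomial in $L$ and $\log(1/\rho(Q))$.
\end{theorem}

\begin{proof}
The minors have polynomial degree, and can be computed exactly by interpolation. Apply Proposition~\ref{prop:transfer} and Lemma~\ref{lem:decision}.
\end{proof}

\subsection{Arbitrary valuations}

We now allow the entries to be arbitrary series. The input consists only of their leading terms $c_{ek}t^{a_{ek}}$, where $e$ is a position on or above the diagonal of $Q^{(k)}$. The coefficients $c_{ek}$ are rational, and the valuations $a_{ek}$ are written in binary. An \emph{$\eps$-perturbation} of $Q$ is a symmetric pencil obtained by multiplying each entry of each $Q^{(k)}$ by an element of the field lying between $(1+\eps)^{-1}$ and $1+\eps$.

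\begin{theorem}\label{th:backward}
Let $p=n$. Let $Q$ be either an instance over $\K$ given by its leading terms, or a real instance with entries $c_{ek}t^{a_{ek}}$, where $t$ is a given positive rational number. In time polynomial in the input size and in $\log(1/\eps)$, we can output a true statement among the following two: ``$Q$ is infeasible'' and ``some $\eps$-perturbation of $Q$ is feasible''.
\end{theorem}

\begin{proof}
Put $\beta=1+\eps/8$, so that $\beta^4\leq1+\eps$. We build an instance $Q'$ with the same nonnegative variables $x_1,\dots,x_n$, and a free variable $y_{ek}$ for each nonzero entry $Q^{(k)}_e$. Its blocks are the $m\times m$ matrix with entries $\sum_kc_{ek}y_{ek}$ and, for each new variable,
\[
\begin{bmatrix}\beta y_{ek}&t^{a_{ek}}x_k\\ t^{a_{ek}}x_k&\beta y_{ek}\end{bmatrix},\qquad
\begin{bmatrix}\beta t^{a_{ek}}x_k&y_{ek}\\ y_{ek}&\beta t^{a_{ek}}x_k\end{bmatrix}.
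\]
These two blocks say that $\beta^{-1}t^{a_{ek}}x_k\leq y_{ek}\leq\beta t^{a_{ek}}x_k$.

A solution $x$ of $Q$ extends to a solution of $Q'$ by putting $y_{ek}=Q^{(k)}_ex_k/c_{ek}$. Conversely, a solution of $Q'_\beta$ satisfies $y_{ek}=\alpha_{ek}t^{a_{ek}}x_k$ for some $\alpha_{ek}\in[\beta^{-2},\beta^2]$. So $x$ solves the pencil with entries $\alpha_{ek}c_{ek}t^{a_{ek}}$ once its diagonal is multiplied by $\beta$. The resulting entries differ from those of $Q$ by factors in $[\beta^{-4},\beta^4]$. Hence it suffices to perform an $(\eps/8)$-test for $Q'$.

Each row of the coefficient matrix of $Q'$ is a rational vector times a power of $t$. So each minor is a rational determinant times a known power of $t$. Over $\K$, we conclude by Proposition~\ref{prop:transfer}. If $t=u/v$ is rational, multiply $Q'$ by a common denominator of its rational coefficients and by $(uv)^a$, where $a=\max|a_{ek}|$. The entries become integers, with $\log H$ polynomial. Each minor is an integer of polynomial size times powers of $u$ and $v$ with known binary exponents. Repeated squaring in floating point arithmetic approximates it in polynomial time, and we conclude by Theorem~\ref{th:core}.
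\end{proof}

\begin{remark}
Over $\K$, a perturbation changes neither signs nor valuations. On the generic instances of~\cite{AGS18}, feasibility depends on nothing else. So Theorem~\ref{th:backward} with $\eps=1$ decides all these instances exactly. For the same reason, the feasibility of $Q_\lambda$ does not depend on $\lambda$ there, that is, $\lambda^*\in\{0,+\infty\}$.
\end{remark}

\subsection{Generic leading coefficients}

\begin{definition}
An instance over $\K$ is \emph{cancellation free} if the valuation of every minor of its coefficient matrix equals the largest valuation of a term in the permutation expansion of that minor.
\end{definition}

This property depends only on the leading terms of the entries. When it holds, they determine the leading terms of all the minors. Ties between permutations are allowed, as long as the tied leading terms do not sum to zero.

\begin{lemma}\label{lem:lift}
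Two cancellation free instances with the same $p$ and the same leading terms have the same threshold.
\end{lemma}

\begin{proof}
Let $A,A'$ be their coefficient matrices, and $W,W'$ the column spaces. Corresponding minors of $A$ and $A'$ either both vanish, or have a ratio infinitesimally close to $1$.

Let $\lambda>0$ be real, and let $X\in W$ have support $S$ and satisfy $X_\lambda\succeq0$. Take the scaling $\nu_i=\sqrt{X_{ii}}$. Then $\hat X$ has unit diagonal, and $\|\hat X\|\leq\max(1,\lambda)$. By Lemma~\ref{lem:basis}, we have $X=\sum_ly_lV_l$, where the $y_l$ and the entries of the $\hat V_l$ are bounded by real numbers.

Perform the same pivots on $A'$. As the same minors vanish, we obtain matrices $V'_l\in W'_S$. The entries of $\hat V'_l$ are those of $\hat V_l$ times factors infinitesimally close to $1$. So $X'=\sum_ly_lV'_l$ is such that $\hat X'-\hat X$ is infinitesimal. For every real $\mu>\lambda$, we have $\hat X_\mu\succeq(\mu-\lambda)\,\mathrm{Id}$, and therefore $\hat X'_\mu$ is positive definite. Thus $X'_\mu\succeq0$, and $X'$ has support $S$. The second threshold is consequently at most the first, and we conclude by symmetry.
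\end{proof}

\begin{theorem}\label{th:leading}
Let $Q$ be a cancellation free instance over $\K$ with $\rho(Q)>0$, whose leading terms have bit size $L$. Its feasibility is determined by its leading terms, and can be decided in time polynomial in $L$ and $\log(1/\rho(Q))$.
\end{theorem}

\begin{proof}
A noncritical instance is feasible if and only if $\lambda^*<1$. By Lemma~\ref{lem:lift}, we may therefore replace each entry by its leading term. The instances $Q_\lambda$ are also cancellation free, since they are obtained by scaling rows of the coefficient matrix.

The leading term of a minor is computed in the standard way~\cite{Mur95}. Consider the optimal assignment problem for the valuations $a_{ek}$ of the submatrix. If it has no assignment of finite weight, the minor is zero. Otherwise, compute an optimal dual solution $(u,v)$, with $a_{ek}\leq u_e+v_k$. The optimal permutations are those which use only entries where equality holds. So the leading coefficient is the determinant of the matrix that has $c_{ek}$ at these entries and $0$ elsewhere, and the valuation is the optimal weight. We conclude by Proposition~\ref{prop:transfer} and Lemma~\ref{lem:decision}.
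\end{proof}

\begin{corollary}\label{cor:generic}
Let $p=n$, and fix arbitrarily the signs and the rational valuations of the entries. Draw the moduli of the nonzero leading coefficients $c_{ek}$ independently and uniformly from $\{1,\dots,K\}$. With probability at least
\[
1-\frac{n2^{m^2+n}+nm^2}{K},
\]
all the instances with these leading terms have the same feasibility status, and it is computed in time polynomial in $m$, $n$, $\log K$, and the bit size of the valuations.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:leading}, it suffices to show that, with this probability, the instance with monomial entries is cancellation free and has margin at least $1/(4K)$.

Up to sign, a minor of the coefficient matrix is $0$, $1$, or one of the at most $2^{m^2+n}$ minors of the matrix $(Q^{(k)}_e)_{e,k}$. If the expansion of such a minor has a nonzero term, then the coefficient of the highest power of $t$ in this expansion is a polynomial of degree at most $n$ in the $c_{ek}$. It is nonzero, since distinct permutations give distinct monomials. By the Schwartz--Zippel lemma, it vanishes with probability at most $n/K$.

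We turn to the margin. If all the diagonal entries are zero, then $Q_\lambda=Q$ and $\rho=1$. Otherwise, let $Q^+$ be obtained from $Q$ by adding $1$ to the signed coefficient of every nonzero diagonal entry. For $x\geq0$, we have $Q^+(x)_{ii}\geq(1+1/K)\,Q(x)_{ii}$, because the coefficients of $Q$ are at most $K$. The off-diagonal entries do not change. Hence
\[
\lambda^*(Q^+)\leq\lambda^*(Q)/(1+1/K).
\]
Let $N\leq nm^2$ be the number of random coefficients. The map $Q\mapsto Q^+$ partitions the $K^N$ possible instances into maximal progressions. Each of these starts at an instance in which some coefficient has its least possible value, so there are at most $NK^{N-1}$ of them. Since $(4K+1)/(4K-1)\leq1+1/K$, each progression contains at most one instance with $|\lambda^*-1|<1/(4K)$. So $\rho<1/(4K)$ has probability at most $N/K$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

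The link between semidefinite feasibility and Shapley operators does not require generic valuations, nor a nonarchimedean field. For rational or dense polynomial entries, the exponentially many hyperplanes excluded in~\cite{AGS18} are replaced by the single condition $\lambda^*\neq1$. As $\lambda^*(Q_\mu)=\lambda^*(Q)/\mu$, it excludes at most one member of each family $(Q_\mu)_{\mu>0}$.

One would like a polynomial-time algorithm for all instances, with no dependence on the margin. We have not obtained one. Already for constant matrices, it would place exact real semidefinite feasibility in $\mathrm P$. By a theorem of Tarasov and Vyalyi~\cite{TV08}, it would then compare the values of arithmetic circuits in polynomial time. Neither problem is known to be in $\mathrm{NP}$, and the former was only recently placed in the counting hierarchy~\cite{Mei26}. Our method stops short for a geometric reason. The solutions of a nearly critical instance are nearly singular after every diagonal scaling, and the directions of their near kernels may require exponentially many bits. It would be interesting to know whether these directions can be found with polynomially many arithmetic operations.

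Finally, our algorithms rely on the ellipsoid method, and we have not tried to optimize their exponents. We do not claim that they share the practical efficiency of the value iteration of~\cite{AGS18}.

\end{document}
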